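# Higman embeddings with optimal filling length: a proof of Birget's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the word problem of a finitely generated group is accepted in symmetric space $S$ if and only if the group embeds in a finitely presented group with filling length $\preceq S$. This was conjectured by Birget. The same construction shows that isodiametric functions correspond in the same way to deterministic exponential time. It also gives a group with linear isodiametric function and doubly exponential Dehn function.

## 1. Introduction

A word is *null* if it represents $1$. For a finite presentation, the filling length $\mathrm{FL}(n)$ is the least $L$ such that every null word of length at most $n$ can be rewritten to the empty word through words of length at most $L$ [Gro, GR]. We write $\mathrm{Area}$ for the Dehn function and $\mathrm{Diam}$ for the least intrinsic isodiametric function. As usual, $f\preceq g$ means $f(n)\le Cg(Cn+C)+Cn+C$ for some $C$, and $\simeq$ is the associated equivalence.

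### Previous results

Birget, Olshanskii, Rips and Sapir [BORS] proved that a finitely generated group has word problem in NP exactly when it embeds in a finitely presented group with polynomial Dehn function. Wagner [Wa] improved their bounds. Birget [Bi, §5] conjectured the analogue for space: the word problem lies in symmetric space $S$ exactly when the group embeds in a finitely presented group with filling length $O(S)$. See also [Ri, Conjecture 2.5.7].

The best result towards the conjecture that I know of is due to Olshanskii [Ol]. He proved the corresponding statement for the *fragmenting free* filling length FFFL of Bridson and Riley [BR], in which loops may leave the basepoint and split. He described an FL-analogue as "still unachievable". The difference is substantial: FL can be exponential while FFFL is linear [BR]. For FL itself, Olshanskii's theorem gives only a bound exponential in $S$.

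### New results

Let $G$ be a finitely generated group and let $S:\mathbb N\to\mathbb N$ be nondecreasing. A machine *accepts the word problem* within a given bound if it accepts exactly the null words, and each null word has an accepting computation within that bound. We assume neither constructibility nor superadditivity of $S$.

**Theorem A (Birget's conjecture).** *The following are equivalent.*

1. *A symmetric Turing machine accepts the word problem of $G$ in space $\preceq S$.*
2. *A deterministic Turing machine accepts it in space $\preceq S$.*
3. *$G$ embeds in a finitely presented group $H$ with $\mathrm{FL}_H\preceq S$.*

*The embedding can be chosen quasi-isometric.*

**Theorem B.** *$G$ embeds in a finitely presented group $H$ with $\mathrm{Diam}_H\preceq S$ if and only if a deterministic Turing machine accepts its word problem in time $2^{S'(n)}$ for some $S'\preceq S$. The embedding can be chosen quasi-isometric.*

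Thus polynomial filling length characterizes PSPACE, and polynomial diameter characterizes EXPTIME, in the sense in which polynomial area characterizes NP.

The construction has the following by-product.

**Theorem C.** *There is a finitely presented group with $\mathrm{Diam}(n)\simeq n$, $\mathrm{FL}(n)\simeq 2^n$ and $\mathrm{Area}(n)\simeq 2^{2^n}$.*

So the double exponential theorem of Cohen and Gersten [Co, Ge] is sharp, and Gromov's question [Gro, §5C] whether $\mathrm{FL}\simeq\mathrm{Diam}$ always holds has a negative answer.

### Method

The key idea comes from the *towers* of Bridson and Riley [BR]. They contract the loop $[s,a^{-m}ra^m]$ by decreasing $m$ one unit at a time. Baumslag–Solitar shortcuts keep every intermediate loop of length $O(\log m)$. Their loops drift a distance $m$ from the basepoint, which is why their FL is large.

We use this kind of contraction to execute each single step of a machine, and we remove the drift in two ways. Every direction in which we count receives a shortcut. Higman's rope trick [Hi] then lets each step be completed in place, so that no drift accumulates during a computation. The sharp bound requires an undistorted embedding of a Bestvina–Brady type group in a right-angled Artin group (§3).

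## 2. Weighted presentations

A *weighted presentation* $P$ is a presentation, possibly infinite, in which each generator has a weight $\|y\|=\|y^{-1}\|\ge1$, with finitely many generators below any given weight. The weight $\|w\|$ of a word is the sum of the weights of its letters. The least weight of a word representing $g$ is $|g|_P$. Finite presentations have unit weights. Implied constants depend only on the presentations involved.

A *move* inserts or deletes a subword $yy^{-1}$, $y^{-1}y$ or $r^{\pm1}$, where $r$ is a relator. We write "$u\leftrightarrow u'$ in space $s$" if moves connect $u$ to $u'$ through words of weight at most $s$. Let $\mathrm{FL}_P(w)$ be the least space needed to reduce a null word $w$ to the empty word.

Let $\mathcal N_P(\rho)$ be the subgroup of the free group generated by the words $uru^{-1}$, with $r$ a relator and $\|u\|+\|r\|\le\rho$. Let $\mathrm{Diam}_P(w)$ be the least $\rho\ge 0$ with $w\in\mathcal N_P(\rho)$.

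Maximizing over null words of weight at most $n$ defines $\mathrm{FL}_P(n)$ and $\mathrm{Diam}_P(n)$. For finite presentations these are the usual functions up to $\simeq$; see [GR, Proposition 1] and [Bi, §2]. Directly from the definitions,
$$\mathrm{Diam}_P(w)\le \mathrm{FL}_P(w),\qquad u\,\mathcal N_P(\rho)\,u^{-1}\subseteq\mathcal N_P(\rho+\|u\|).\tag{1}$$

### Controlled substitutions

A substitution $\theta:P\to P'$ of words for generators is *controlled* if it satisfies three conditions.

- **(C1)** $\|\theta(y)\|=O(\|y\|)$ for generators $y$. For relators $r$, the word $\theta(r)$ is null and $\mathrm{FL}_{P'}(\theta(r))=O(\|r\|)$.
- **(C2)** $|g|_P=O(|\theta(g)|_{P'})$. In particular, the induced homomorphism is injective.
- **(C3)** Every null word $w$ of $P'$ reduces to the empty word in space $O(\|w\|)$ if we also allow *oracle moves*. These insert or delete $\theta(u)$, where $u$ is a null word of $P$ of weight $O(\|w\|)$.

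**Lemma 1.** *If $\theta$ is controlled, then $\mathrm{FL}_{P'}\preceq\mathrm{FL}_P$ and $\mathrm{Diam}_{P'}\preceq\mathrm{Diam}_P$.*

*Proof.* Apply $\theta$ to an optimal reduction of $u$. By (C1), this simulates an oracle move in additional space $O(\mathrm{FL}_P(u))$, which gives the first claim.

By (C1) and (1), $\theta(\mathcal N_P(\rho))\subseteq\mathcal N_{P'}(O(\rho))$. In the free group, each move in (C3) either does nothing or multiplies the current word by a conjugate of some $r^{\pm1}$ or $\theta(u)$. The conjugator has weight $O(\|w\|)$. Now (1) gives the second claim. ∎

We use two immediate examples.

*Products.* The inclusion of $P$ in its free product with a presentation of linear FL is controlled. The same holds for a direct product, provided letters of different factors can be interchanged in linear space.

*Elimination.* Suppose the generators of $P'$ are among those of $P$, with the same weights. If $\theta$ fixes them, satisfies (C1) and induces an isomorphism, then it is controlled. Here (C3) needs only one oracle move.

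**Lemma 2.** *Let $P'$ be obtained from $P$ by adding finitely many stable letters, and relators, so that it presents a multiple HNN extension of the group of $P$. Assume:*

- *(a) $|g|_P=O(|g|_{P'})$ for $g$ in any associated subgroup.*
- *(b) If $g$ lies in the domain of a stable letter $s$ and $g'=s^{-1}gs$, then some words $u,u'$ over $P$ representing $g,g'$ satisfy $s^{-1}us\leftrightarrow u'$ in space $O(1+|g|_P+|g'|_P)$.*

*Then the inclusion $P\to P'$ is controlled.*

*Proof.* Let $w$ represent an element of the base group. By Britton's lemma we can remove its stable letters by successively replacing pinches with words of least weight over $P$. At every stage, the current word arises from $w$ by replacing disjoint subwords that represent elements of associated subgroups. By (a), it has weight $O(\|w\|)$. This proves (C2). By (b), each replacement can be made in space $O(\|w\|)$ with the help of oracle moves. This proves (C3). ∎

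We present a finite group by its multiplication table, with unit weights.

**Lemma 3.** *Let $P$ present $\Gamma$, let $M$ be a finite group, and let $N\ge30C$ with $C\ge1$. Let $R$ be a set of words $k_1g_1\cdots k_Ng_N$, where $k_i\in M\setminus\{1\}$ and the $g_i$ are words over $P$ that are nontrivial in $\Gamma$. Assume:*

- *(a) Any sequence of four consecutive syllables, viewed as group elements, occurs at most once among the cyclic words $r^{\pm1}$, $r\in R$.*
- *(b) Within each $r\in R$, $\|g_i\|\le C|g_j|_P$ for all $i,j$.*

*Then the inclusion $P\to\langle P,M\mid R\rangle$ is controlled.*

*Proof.* By (a), a piece of the symmetrized set in $\Gamma*M$ has at most five syllables. So $C'(3/N)$ holds. Greendlinger's lemma for free products [LS, Theorem V.9.3] states that under $C'(\lambda)$, $\lambda\le1/6$, the normal form of a nontrivial element of the normal closure contains more than $(1-3\lambda)|r|$ consecutive syllables of a cyclically reduced element $r$ of the symmetrized set. Here that means more than $2N-18$ syllables.

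Given a word $w$, put it in normal form in $\Gamma*M$, with syllables of least weight. If it contains $2N-20$ consecutive syllables of a cyclic word $r^{\pm1}$, replace them by the inverse of the remaining $20$, and repeat.

Put $\omega=\min_j|g_j|_P$ for this $r$. A replacement removes weight at least $(N-10)(1+\omega)$ and adds at most $10(1+C\omega)$, so the weight drops by at least $1$. Also $\|r\|\le N(1+C\omega)=O(\|w\|)$. Hence, with oracle moves, the process runs in space $O(\|w\|)$. It ends at a word $w'$ with $\|w'\|\le\|w\|$.

Suppose $w$ represents the image of $\gamma\in\Gamma$. The normal forms of $w'\gamma^{-1}$ and $w'$ differ only in a last syllable. Greendlinger's lemma therefore forces $w'=\gamma$ in $\Gamma*M$. This gives (C2), and the case $\gamma=1$ gives (C3). ∎

### Counters

For $v\in\mathbb Z^d$ put $\|v\|=\log_2(1+|v|_1)$. This function is subadditive, and it is at least $1$ when $v\ne0$.

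A *counter presentation* has finitely many *basic* generators of weight $1$, some of which are called *counters*. For each counter $x$ and each $m\ge2$ there is a further single letter $x^m$, of weight $\|m\|$. The relations include the *additive relations* $x^mx^{m'}=x^{m+m'}$ for $m,m'\ge1$. We write $x^{-m}$ for the inverse letter and $x^0$ for the empty word.

If $[x,y]$ is a relator, then $x^my^l\leftrightarrow y^lx^m$ in space $O(\|m\|+\|l\|)$. For positive exponents, pass through the words $x^{m-i}y^jxy^{l-j}x^{i-1}$; the other signs are similar. We call such a unit-by-unit argument *counting*. It is the rewriting form of the tower contraction in [BR].

Consider a graph product of finitely many copies of $\mathbb Z^D$, with all standard generators counters. A product of nontrivial syllables is *reduced* if any two syllables at the same vertex are separated by a syllable at a different, nonadjacent vertex. Every expression can be reduced by interchanging commuting neighbours, merging syllables and deleting trivial ones. Two reduced expressions for one element differ only by interchanges [Gre].

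By counting and subadditivity, FL is therefore linear for these presentations. Moreover,
$$|g|\ \ge\ \sum_j\|u_j\|\tag{2}$$
whenever $u_1,u_2,\ldots$ are the syllables of a reduced expression for $g$.

## 3. An undistorted universal polygon

Fix $\kappa\ge7$ and $A=\mathbb Z^D$. Indices $i$ lie in $\mathbb Z/\kappa$.

**Proposition 4.** *There are a graph product $B$ of finitely many copies of $A$ and homomorphisms $\bar a_i:A\to B$ with the following properties. Each $\bar a_i(v)$ is a product of powers of pairwise commuting counters, with exponents linear in $v$. If $E$ is the subgroup generated by all the $\bar a_i(v)$, then:*

1. *$\bar a_0(v)\cdots\bar a_{\kappa-1}(v)=1$ for all $v$.*
2. *If homomorphisms $f_i:A\to\Gamma$ satisfy $f_0(v)\cdots f_{\kappa-1}(v)=1$ for all $v$, then $\bar a_i(v)\mapsto f_i(v)$ defines a homomorphism $E\to\Gamma$.*
3. *Every $e\in E$ is a product $\prod_j\bar a_{i_j}(v_j)$ with $\sum_j\|v_j\|\le(3\kappa+1)|e|_B$.*

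*Proof.* Let $B_0$ be the graph product, over the $\kappa$-cycle, of copies $X_i=\{x_i^v\}$ of $A$. Let $E_0$ be the kernel of the map $B_0\to A$, $x_i^v\mapsto v$. Put $a_i(v)=x_i^vx_{i+1}^{-v}\in E_0$. Clearly $a_0(v)\cdots a_{\kappa-1}(v)=1$.

For $D=1$, $E_0$ is a Bestvina–Brady group, and its universal property is the presentation of Dicks and Leary [DL]. It is distorted in $B_0$ [Tr], so we will need a different embedding.

**The universal property.** Given the $f_i$, put $F_i(v)=f_0(v)\cdots f_{i-1}(v)$. Then $F_{i+1}=F_if_i$ for every $i$ modulo $\kappa$. Let $X_i$ act on the set $\Gamma\times A$ by
$$(\gamma,v)\cdot x_i^u=(\gamma F_i(v)F_i(v+u)^{-1},\,v+u).$$
Both $x_i^ux_{i+1}^{u'}$ and $x_{i+1}^{u'}x_i^u$ send $(\gamma,v)$ to
$$(\gamma F_i(v)f_i(-u')F_i(v+u+u')^{-1},\,v+u+u').$$
So $B_0$ acts, and the action commutes with left multiplication by $\Gamma$. The formula $(1,0)\cdot e=(\varphi(e),0)$ therefore defines a homomorphism $\varphi:E_0\to\Gamma$. It sends $a_i(v)$ to $F_i(v)^{-1}F_{i+1}(v)=f_i(v)$.

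**An upper bound.** Let $e=x_{i_1}^{u_1}\cdots x_{i_m}^{u_m}\in E_0$ be reduced. Put $\ell=\sum\|u_j\|$ and $h_j=u_1+\dots+u_j$, so that $h_0=h_m=0$.

Split $\{1,\dots,m\}$ greedily from the left into maximal intervals, called *blocks*, on each of which the indices $i_j$ have pairwise distance at most $2$ in the cycle. As $\kappa\ge7$, the indices of a block $[j_0,j_1]$ lie in some set $\{c-1,c,c+1\}$. The product over the block is then
$$x_c^{-h_{j_0-1}}\Big(\prod_{j=j_0}^{j_1}x_{i_j}^{u_j}x_c^{-u_j}\Big)x_c^{h_{j_1}}.$$
Each factor in parentheses is trivial or of the form $a_i(\pm u_j)$. Between consecutive blocks we obtain a term $x_c^hx_{c'}^{-h}=a_c(h)\cdots a_{c'-1}(h)$.

Write $h_J$ for the value of $h_j$ at the end of the block $J$. We have expressed $e$ as a product of elements $a_i(v)$ with
$$\sum\|v\|\ \le\ \ell+\kappa\sum_{J\text{ not last}}\|h_J\|.\tag{3}$$
In particular, the $a_i(v)$ generate $E_0$.

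**The embedding.** For distinct $p,q\in\mathbb Z/\kappa$, let $T=\{p,p+1,q,q+1\}$ and let $\chi$ be the indicator function of the arc $\{p+1,\dots,q\}$. Form the graph product $B_{pq}$ from $B_0$ by adding a copy $\{y^v\}$ of $A$ that is adjacent to $X_i$ exactly for $i\in T$. Put
$$\psi_{pq}(a_i(v))=x_i^v\,y^{(\chi(i+1)-\chi(i))v}\,x_{i+1}^{-v}.$$
The $y$-term occurs only for $i=p,q$, so the three terms commute. The product over all $i$ telescopes to $1$. By the universal property, $\psi_{pq}$ is a homomorphism $E_0\to B_{pq}$. It is injective, since killing $y$ recovers the inclusion $E_0\le B_0$.

Set $B=\prod_{p\ne q}B_{pq}$, $\iota=(\psi_{pq})$ and $\bar a_i=\iota a_i$. Statements 1 and 2 follow.

**A lower bound.** Since $e=\prod_{j<m}x_{i_j}^{h_j}x_{i_{j+1}}^{-h_j}$, telescoping gives
$$\psi_{pq}(e)=x_{i_1}^{u_1}y^{\epsilon_1h_1}x_{i_2}^{u_2}y^{\epsilon_2h_2}\cdots x_{i_m}^{u_m},\qquad\epsilon_j=\chi(i_{j+1})-\chi(i_j).$$
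Merge those $y$-syllables that are separated only by syllables with indices in $T$, and delete the trivial ones. The result is reduced.

Call $j<j'$ a *$(p,q)$-crossing* if $i_j,i_{j'}\notin T$, $\chi(i_j)\ne\chi(i_{j'})$, and $i_l\in T$ for $j<l<j'$. The merged $y$-exponent between positions $j$ and $j'$ is
$$\eta=\sum_{j\le l<j'}\epsilon_lh_l=\pm h_j+\sum_{j<l<j'}\big(\chi(i_{j'})-\chi(i_l)\big)u_l.\tag{4}$$
By (2), the sum of $\|\eta\|$ over all $(p,q)$ and all crossings is at most $|\iota e|_B$. Also $\ell\le|\iota e|_B$.

Let $J=[j_0,j_1]$ be a block other than the last. By maximality, two indices $i,i'$ at distance at least $3$ occur in positions of $[j_0,j_1+1]$. For $(p,q)=(i+1,i'+1)$, both lie outside $T$ and they have different $\chi$-values. So there is a $(p,q)$-crossing with $j_0\le j<j'\le j_1+1$. By (4),
$$\|h_J\|\le\|\eta\|+2\sum_{l\in J}\|u_l\|.$$
Different blocks give different crossings, because $j\in J$. Hence $\sum_J\|h_J\|\le3|\iota e|_B$, and (3) proves statement 3. ∎

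## 4. From affine presentations to finite presentations

An *affine presentation* has generators $z_q(v)$ of weight $1+\|v\|$. Here $q$ ranges over a finite set and $v\in\mathbb Z^{d_q}$, with $d_q\ge0$. Its relators form finitely many families
$$z_{q_1}(\alpha_1(u))^{\pm1}\cdots z_{q_l}(\alpha_l(u))^{\pm1}\qquad(u\in\mathbb Z^D),$$
where the $\alpha_j$ are integer affine maps. Single generators and single relators are special cases.

**Theorem D.** *For every affine presentation $Z$ there is a finite chain of controlled substitutions from $Z$ to a finite presentation $H$. Consequently the group of $Z$ embeds in that of $H$ with bi-Lipschitz change of length, $\mathrm{FL}_H\preceq\mathrm{FL}_Z$, and $\mathrm{Diam}_H\preceq\mathrm{Diam}_Z$.*

*Proof.* **Step 1: finitely many basic generators.** Put $C=2+\max d_q$ and $N=30C$. For each $q$ and $1\le i\le N$, take a free abelian group with a basis of $d_q+1$ counters. Write its element with coordinates $(v,1)$ as $g_{q,i}(v)=a_{q,i}^ve_{q,i}$. This word has least possible weight, which lies between $1+\|v\|$ and $1+d_q\|v\|$.

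Let $P$ be the free product of $Z$ with all these groups. Take $M=\{1,k\}$ and put
$$U_q(v)=k\,g_{q,1}(v)\,k\,g_{q,2}(v)\cdots k\,g_{q,N}(v).$$
Lemma 3 applies to the relators $U_q(v)z_q(v)^{-1}$, whose last syllable is $g_{q,N}(v)z_q(v)^{-1}$. Indeed, the projection of any $P$-syllable to the abelian factors determines $q$, $i$, $v$ and the orientation, which gives (a). The same projection gives (b).

Eliminate the letters $z_q(v)$ by substituting $U_q(v)$. This leaves a counter presentation. After splitting off the constant terms of the exponents, each family of relators coming from $Z$ has the form
$$R(u)=c_0\,x_0^{\lambda_0(u)}c_1\cdots x_{\kappa-1}^{\lambda_{\kappa-1}(u)}c_\kappa.$$
Here the $c_i$ are fixed words in basic generators, the $x_i$ are counters, and the $\lambda_i$ are linear. Put
$$f_i(u)=(c_0\cdots c_i)\,x_i^{\lambda_i(u)}\,(c_0\cdots c_i)^{-1}.$$
Then $R(u)R(0)^{-1}$ is freely equal to
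$$f_0(u)\cdots f_{\kappa-1}(u).\tag{5}$$
Replace each family $R(u)$ by the single relator $R(0)$ and the *polygon relators* (5). The identity substitution is controlled. Call the resulting presentation $L$. By padding, we may assume that all families have the same $D\ge1$ and the same $\kappa\ge7$.

**Step 2: removing the polygon relators.** Take $B$ and $E$ from Proposition 4 and pass to $B\times L$, imposing commutation of basic generators. By counting, $L\to B\times L$ is controlled.

Each family (5) gives a homomorphism $\varphi:E\to L$. By Proposition 4(3), $|\varphi(e)|_L=O(|e|_B)$. For each family, add a stable letter $s$ with the finitely many relations
$$s^{-1}\bar a_i(\varepsilon)s=\bar a_i(\varepsilon)f_i(\varepsilon),$$
where $\varepsilon$ ranges over the standard basis vectors of $A$ and their negatives. This presents the HNN extension along the injections $(e,1)\mapsto(e,\varphi(e))$.

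Let $v'$ follow a shortest lattice path from $0$ to $v$, and pass through the words $\bar a_i(v')f_i(v')\,s^{-1}\bar a_i(v-v')s$. This counting argument gives
$$s^{-1}\bar a_i(v)s\leftrightarrow\bar a_i(v)f_i(v)\quad\text{in space }O(1+\|v\|).\tag{6}$$
It uses no polygon relator.

We check the hypotheses of Lemma 2. Hypothesis (b) follows from (6) and Proposition 4(3). For (a), both $(e,1)$ and $(e,\varphi(e))$ have length $O(|e|_B)$ in $B\times L$. Their lengths in the extension are at least $|e|_B$, because killing $L$ and the stable letters retracts it onto $B$. So the inclusion is controlled.

By (6) and the linear filling length of $B$, we have, in space $O(1+\|u\|)$ and without polygon relators,
$$1\leftrightarrow s^{-1}\Big(\prod_i\bar a_i(u)\Big)s\leftrightarrow\prod_i\bar a_i(u)f_i(u)\leftrightarrow\prod_i\bar a_i(u)\prod_if_i(u)\leftrightarrow\prod_if_i(u).$$
The word (5) depends only on $\lambda(u)=(\lambda_i(u))_i$. The map $\lambda$ has a linear section over its image, so we may choose $u$ with $|u|_1=O(|\lambda(u)|_1)$. The space used is then linear in the weight of the relator.

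Hence deleting all polygon relators is controlled. We obtain a counter presentation $K$ with only finitely many relations besides the additive ones.

**Step 3: shortcuts.** Pass to $K\times\langle t\rangle$, where $t$ is a new counter. For $c=t$, and for $c=xt$ with $x$ a counter of $K$, add a stable letter $b_c$ with the relation $b_c^{-1}cb_c=cc$. We spell $(xt)^m$ as $x^mt^m$.

Hypothesis (b) of Lemma 2 holds by counting. For (a), let $\mu(w)$ be the sum of the absolute exponents of the $t$-letters of $w$, so that $\mu(w)\le2^{\|w\|}$. A word without the letters $b_c$ that represents $c^j$ has $t$-exponent sum $j$. Therefore replacing a pinch by a power of $c$ at most doubles $\mu$. If $w$ represents $c^m$, it follows that $|m|\le4^{\|w\|}$, and hence $\|m\|=O(\|w\|)$. So this inclusion is controlled too.

Let $H$ be the finite presentation consisting of the basic generators and the non-additive relations. It presents the same group. It remains to eliminate the power letters. Define words $\sigma_c(m)$ of length $O(\|m\|)$ by letting $\sigma_c(0)$ be empty and putting
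$$\sigma_c(2m+\delta)=b_c^{-1}\sigma_c(m)\,b_c\,c^\delta\qquad(\delta\in\{0,1\},\ 2m+\delta>0).$$
Binary carrying, using $b_ccc\leftrightarrow cb_c$, gives $\sigma_c(m)c\leftrightarrow\sigma_c(m+1)$ in space $O(\|m+1\|)$.

Repeatedly decrementing both arguments turns $\sigma_c(m+m')\sigma_c(m')^{-1}$ into $\sigma_c(m)$. Hence $\sigma_c(m)\sigma_c(m')\leftrightarrow\sigma_c(m+m')$ in space $O(\|m\|+\|m'\|)$. By counting, $\sigma_{xt}(m)$ and $\sigma_t(m')$ can be interchanged within the same bound.

The substitution
$$t^m\mapsto\sigma_t(m),\qquad x^m\mapsto\sigma_{xt}(m)\sigma_t(m)^{-1}\qquad(m\ge2)$$
therefore satisfies (C1), and is a controlled elimination. ∎

## 5. Machines acting on integers

Fix a finite generating set $X$ of $G$. Suppose that a symmetric [LP] or alternating [CKS] Turing machine accepts the word problem in space $\preceq S$. Replacing $S$ by an equivalent function, we may assume that the space is at most $S(n)$ and that $S(n)>n$.

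### Stack machines

A *stack machine* has finitely many states, including $q_0$ and $q_{\rm acc}$, and finitely many stacks over a finite alphabet $\Sigma\supseteq X^{\pm1}\cup\{\bot\}$. A configuration $c$ consists of a state and a word on each stack, with the top at the right. For a tuple of words $\xi$, let $\xi c$ be obtained by placing these words beneath those of $c$.

There are finitely many *rules*, each a triple of configurations $(c;c',c'')$. The *accepted* configurations form the least set that contains all configurations in state $q_{\rm acc}$, and contains $\xi c$ whenever it contains the *premises* $\xi c'$ and $\xi c''$.

The machine is *symmetric* if its rules come in pairs $(c;c',c')$ and $(c';c,c)$. In that case the rules define an undirected graph on configurations, and acceptance means being connected to state $q_{\rm acc}$.

The input configuration for $w$ has state $q_0$ and $\bot$ on each stack. The first stack also carries $w$, with its first letter on top.

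Cut each tape of our Turing machine at the head into two stacks, and use reversible rules to add blanks at the ends of the tape. This gives a stack machine that accepts exactly the null words, using configurations of total length $O(S(|w|))$. It is symmetric if the Turing machine is.

### Encoding

We encode stacks by integers, as in modular machines [AC]. Identify $\Sigma$ with the digits $1,\dots,p-2$ in base $p=|\Sigma|+2$. Placing an integer $\xi$ beneath a word $u$ gives the integer $p^{|u|}\xi+u$. We now allow *arbitrary* integers as stack contents. Each map $\xi\mapsto\xi c$ is then an affine injection. For configurations that encode words over $\Sigma$, acceptance is unchanged, since the premises of any applicable rule again encode words.

The base-$p$ expansion of an integer $m$ is eventually constant on the left, with digit $0$ or $p-1$. Let $w(m)$ be its longest suffix over $X^{\pm1}$.

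We make two modifications.

*Input.* Add an input stack and a state $q_*$. In state $q_*$, if the top digit of the input stack lies in $X^{\pm1}$, the machine moves it to the first stack. For any other top digit, including $0$ and $p-1$, it changes state to $q_0$ and does nothing else. In the symmetric case, add the reverse rules too.

*Padding* (compare [Ol, §2]). Add a padding stack. In each rule, put copies of the digit $1$ on this stack so that the three configurations have equal total length.

Let $c(m,f)$ be the configuration in state $q_*$ with input $m$, padding $f$, and $\bot$ on all other stacks. Let $\operatorname{len}(m)$ be the least $l\ge0$ with $-p^l\le m<p^l$. The *level* $\Lambda(c)$ is the sum of $\operatorname{len}$ over the stacks of $c$. If $c$ has stack vector $v$, then $1+\Lambda(c)$ and $1+\|v\|$ agree up to constant factors.

**Lemma 5.**

1. *The three configurations in an instance of a rule have the same level.*
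2. *If $c(m,f)$ is accepted, then $w(m)=1$ in $G$.*
3. *If $w$ is null, then some $c(m,f)$ with $w(m)=w$ and level $O(S(|w|))$ is accepted.*

*Proof.* For $1\le j\le p-2$ we have $\operatorname{len}(pm+j)=\operatorname{len}(m)+1$. The rules that mention other digits change no stack. This proves 1.

For 2, project a configuration to the unmodified machine by running the input rules forward until the state is no longer $q_*$, and then forgetting the two new stacks. An instance of a rule projects to an instance of a rule or to an equality. So accepted configurations project to accepted ones. The projection of $c(m,f)$ is the input configuration for $w(m)$.

For 3, let $m$ encode $w$. Let $f$ encode a string of $1$'s as long as the largest configuration in an accepting derivation for $w$. The padding never runs out, so that derivation lifts. ∎

Both constructions below use the generators $X$ and $y(m)$, $m\in\mathbb Z$, with the affine relations
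$$y(pm+x)=y(m)\,x\quad(x\in X^{\pm1}),\qquad y(pm+j)=1\quad(\text{all other digits }j).\tag{7}$$
These give $y(m)\leftrightarrow w(m)$ in space $O(1+\|m\|)$.

## 6. Proof of Theorem A

**1 ⇒ 3.** Take a symmetric machine as in §5. Let $Z$ have generators $X$, $y(m)$ and $z(m,c)$, where $m\in\mathbb Z$ and $c$ is a configuration. Its relations are (7) and
$$\begin{aligned}
z(m,\xi c)&=z(m,\xi c')&&\text{for each rule }(c;c',c'),\\
z(m,c)&=1&&\text{for }c\text{ in state }q_{\rm acc},\\
z(m,c(m,f))&=y(m).
\end{aligned}$$
This is an affine presentation. The coordinate $m$ is a record of the input that no rule changes.

Consider pairs $(m,\mathcal C)$, where $\mathcal C$ is a component of the configuration graph. Assign each pair a value as follows.

- If $\mathcal C$ contains some $c(m,f)$, the value is $w(m)\in G$.
- If $\mathcal C$ contains a configuration in state $q_{\rm acc}$, the value is $1$.
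- Otherwise the value is a new free generator, which we identify with one chosen letter $z(m,c)$, $c\in\mathcal C$.

By Lemma 5(2), the first two cases agree when both apply. Let $F$ be the free group on the new generators. Fix $X$, send $y(m)$ to $w(m)$, and send $z(m,c)$ to the value of its pair. This defines a surjective homomorphism $\pi$ from the group of $Z$ to $G*F$.

By Lemma 5(1), the level is constant on each component. So every generator of weight $n$ can be converted, in space $O(n)$, to a word in $X$ and the chosen letters.

If $w$ is a null word of $G$, Lemma 5(3) gives
$$w\leftrightarrow y(m)\leftrightarrow z(m,c(m,f))\leftrightarrow\cdots\leftrightarrow1$$
in space $O(S(|w|))$.

Now take a word of weight $n$ with trivial image under $\pi$. Convert its letters one at a time, obtaining a word of weight $O(n)$ that is null in $G*F$. By the normal form theorem for free products, it can be emptied by free cancellations and deletions of null words of $G$. This takes space $O(S(O(n)))$.

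Hence $\pi$ is an isomorphism and $\mathrm{FL}_Z\preceq S$. The retraction onto $G$ sends a generator of weight $n$ to an element of length $O(n)$, so $G$ is undistorted. Theorem D now gives a quasi-isometric embedding of $G$ in a finitely presented group $H$ with $\mathrm{FL}_H\preceq S$.

**3 ⇒ 2.** Rewrite the input in the generators of $H$. The words of length at most $s$, joined by moves, form an undirected graph with $2^{O(s)}$ vertices. Undirected connectivity is decidable in logarithmic space [Re]. So we can test in space $O(s)$ whether the input is connected to the empty word. Try $s=1,2,\dots$ in turn.

**2 ⇒ 1.** Deterministic space is contained in symmetric space [LP]. ∎

## 7. Proof of Theorem B

Suppose $G\le H$ with $\mathrm{Diam}_H\preceq S$. The subgroup $\mathcal N_H(\rho)$ has generators of total length $2^{O(\rho)}$. Stallings folding [St] tests membership in time polynomial in this length and the input length. Trying $\rho=1,2,\dots$ gives the required machine. This direction is essentially in [Bi].

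For the converse, deterministic time $T(n)\ge n$ is contained in alternating space $O(\log T(n))$ [CKS]. The simulation guesses the halting time in binary, so it needs no constructibility. We may therefore use the machine of §5.

Number its rules $1,\dots,J$, and let $N$ be a large integer. Choose a finite cyclic group $M$ and elements $k_{j,i}\in M$, for $0\le j\le J$ and $1\le i\le N$, such that all the $k_{j,i}^{\pm1}$ are distinct and $k_{j,1}\cdots k_{j,N}=1$. For example, in additive notation, take distinct powers of $2$ for $i<N$ and work modulo a large integer. Put
$$W_j(g)=k_{j,1}\,g\,k_{j,2}\,g\cdots k_{j,N}\,g.$$

Let $Z$ have generators $X$, $M\setminus\{1\}$, $y(m)$ and $z(c)$. Its relations are (7), the table of $M$, the relations $z(c)=1$ for $c$ in state $q_{\rm acc}$, and
$$W_j\big(z(\xi c')^2z(\xi c'')^3\big)=z(\xi c),\qquad W_0\big(z(c(m,f))^2\big)=y(m).\tag{8}$$
Here $(c;c',c'')$ is the $j$th rule. We call $c(m,f)$ the premise of the second relation. The presentation $Z$ is affine.

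**A comparison presentation.** Let $P_0$ have generators $X$, $y(m)$ and $z(c)$. Its relators are those of (7), all null words of $G$, and $z(c)$ for every accepted $c$. It presents $G*F$, where $F$ is free on the unaccepted configurations. It has linear FL, and $G$ is undistorted in it.

Let $R$ consist of the relators $W_j(g)h^{-1}$ from (8) that have an unaccepted premise. We check the hypotheses of Lemma 3.

In $G*F$, the element $g$ is a positive word in $F$ of length $2$, $3$ or $5$. For fixed $j$ it determines $\xi$, or $(m,f)$ when $j=0$. Any $M$-syllable determines $j$, the position and the orientation. This gives (a).

In both $g$ and the last syllable $gh^{-1}$, some unaccepted premise has nonzero exponent sum. So both are nontrivial, with length at least the weight of that premise. By Lemma 5(1), (b) holds with a constant $C$ independent of $N$ and $M$. We choose $N\ge30C$.

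Thus $P_1=\langle P_0,M\mid R\rangle$ has linear FL and contains $G$ undistorted. It has the same generators as $Z$. Every relation of $Z$ holds in $P_1$: in each omitted relation (8), both sides are trivial, by the definition of acceptance and Lemma 5(2).

**The relators of $P_1$ have small diameter in $Z$.** Let $\Phi$ be the free group on the $M$-letters. The kernel of $\Phi\to M$ is finitely generated, so it lies in some $\mathcal N_Z(\rho_0)$. For $\rho\ge\rho_0$, let $\mathcal N^*(\rho)$ be generated by all $\Phi$-conjugates of $\mathcal N_Z(\rho)$. Every element of $\Phi$ is an element of that kernel times at most one letter. By (1),
$$\mathcal N^*(\rho)\subseteq\mathcal N_Z(\rho+1).$$
This is why $M$ must be finite: repeated conjugation by it causes no drift.

The word $W_j(g)$ is freely a product of $\Phi$-conjugates of $g$ and an element of the kernel. Hence $g\in\mathcal N^*(\rho)$ implies $W_j(g)\in\mathcal N^*(\rho)$.

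Choose $\rho=O(1+\Lambda)$ larger than $\rho_0$ and the weights of all the machine relators of level $\Lambda$. Induction on the accepting derivation shows that $z(c)\in\mathcal N^*(\rho)$ for every accepted $c$ of level $\Lambda$. By Lemma 5(3), (8) and (7), every null word $w$ of $G$ then lies in $\mathcal N_Z(O(S(|w|)))$.

So every relator $r$ of $P_1$ lies in $\mathcal N_Z(O(S(\lceil\|r\|\rceil)))$. In particular, $Z$ and $P_1$ present the same group. A null word of weight $n$ lies in $\mathcal N_{P_1}(O(n))$, and hence in $\mathcal N_Z(O(S(O(n))))$ by (1). Thus $\mathrm{Diam}_Z\preceq S$, and Theorem D finishes the proof. ∎

## 8. Proof of Theorem C

Apply Theorem D to the affine presentation
$$Z=\langle\, z(m)\mid z(0),\ z(1),\ z(m+1)z(m-1)z(m)^{-3}\ \ (m\in\mathbb Z)\,\rangle.$$
By induction in both directions, $z(m)$ lies in the subgroup generated by the relators of weight $O(1+\|m\|)$. No conjugation is needed. So $\mathrm{Diam}_Z$ is linear, and therefore so is $\mathrm{Diam}_H$.

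We bound the area from below by the standard central extension method (compare [BMS]). Define $\beta:\mathbb Z\to\mathbb Z$ by
$$\beta(0)=0,\qquad\beta(1)=1,\qquad\beta(m+1)+\beta(m-1)=3\beta(m).$$
This function is odd, and $\beta(m)\ge2^{m-1}$ for $m\ge1$.

In Step 1, $z(m)$ becomes $U(m)=\prod_{i=1}^Nk\,a_i^me_i$. Form $\widetilde L$ from $L$ by adding a central generator $\zeta$ and replacing the relation $U(1)=1$ by $U(1)=\zeta$. Then $U(m)=\zeta^{\beta(m)}$ in $\widetilde L$.

To see that $\zeta$ has infinite order, we use a group of the kind introduced by P. Hall [Ha]. On $\bigoplus_{\mathbb Z}\mathbb Z$, take the bilinear cocycle whose value on the basis pair $(i,j)$ is $\beta(j-i)$ for $i<j$, and $0$ otherwise. It defines a central extension by $\langle\zeta\rangle\cong\mathbb Z$ in which lifts $\varepsilon_i$ of the basis satisfy $[\varepsilon_i,\varepsilon_j]=\zeta^{\beta(j-i)}$. The cocycle is shift-invariant, so we may adjoin $\tau$ with $\tau^{-1}\varepsilon_i\tau=\varepsilon_{i+1}$.

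Fix $\zeta$ and send
$$e_1,e_3\mapsto\varepsilon_0^{-1},\qquad e_5,e_7\mapsto\varepsilon_0,\qquad a_2,a_6\mapsto\tau^{-1},\qquad a_4,a_8\mapsto\tau.$$
Send all other basic generators to $1$. Then $U(m)\mapsto[\varepsilon_0,\varepsilon_m]=\zeta^{\beta(m)}$, and all relations of $\widetilde L$ are respected. Hence $\zeta$ has infinite order in $\widetilde L$.

The polygon relations hold in $\widetilde L$. We can therefore repeat Steps 2 and 3 over $\widetilde L$, multiplying each associated subgroup by $\langle\zeta\rangle$ and letting each stable letter fix $\zeta$. These are again direct products and HNN extensions. In the resulting group $\widetilde H$, the element $\zeta$ is central and has infinite order. Every defining relator of $H$ is trivial in $\widetilde H$, except that $U(1)=\zeta$.

Spell $U(2^n)$ using the shortcuts of Step 3. This is a null word of $H$ of length $O(n)$, and it equals $\zeta^{\beta(2^n)}$ in $\widetilde H$. Its area is therefore at least $\beta(2^n)\ge2^{2^n-1}$.

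Finally, every finite presentation satisfies
$$\mathrm{Area}(n)\le C^{\mathrm{FL}(n)}\quad\text{and}\quad\mathrm{FL}(n)\le C^{\mathrm{Diam}(n)+n}$$
for some $C$; see [GR] or [Bi, §2]. With the linear diameter bound and the lower bound on area, these give $\mathrm{FL}_H\simeq2^n$ and $\mathrm{Area}_H\simeq2^{2^n}$. ∎

## References

- [AC] S. Aanderaa, D. E. Cohen, Modular machines and the Higman–Clapham–Valiev embedding theorem, in *Word Problems II*, North-Holland, 1980.
- [BMS] G. Baumslag, C. F. Miller III, H. Short, Isoperimetric inequalities and the homology of groups, *Invent. Math.* 113 (1993).
- [Bi] J.-C. Birget, Functions on groups and computational complexity, *Internat. J. Algebra Comput.* 14 (2004); arXiv:math/0202124.
- [BORS] J.-C. Birget, A. Yu. Olshanskii, E. Rips, M. Sapir, Isoperimetric functions of groups and computational complexity of the word problem, *Ann. of Math.* 156 (2002).
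- [BR] M. R. Bridson, T. R. Riley, Free and fragmenting filling length, *J. Algebra* 307 (2007).
- [CKS] A. Chandra, D. Kozen, L. Stockmeyer, Alternation, *J. ACM* 28 (1981).
- [Co] D. E. Cohen, Isodiametric and isoperimetric inequalities for group presentations, *Internat. J. Algebra Comput.* 1 (1991).
- [DL] W. Dicks, I. Leary, Presentations for subgroups of Artin groups, *Proc. Amer. Math. Soc.* 127 (1999).
- [Ge] S. M. Gersten, The double exponential theorem for isodiametric and isoperimetric functions, *Internat. J. Algebra Comput.* 1 (1991).
- [GR] S. M. Gersten, T. R. Riley, Filling length in finitely presentable groups, *Geom. Dedicata* 92 (2002).
- [Gre] E. R. Green, *Graph products of groups*, PhD thesis, University of Leeds, 1990.
- [Gro] M. Gromov, *Asymptotic invariants of infinite groups*, LMS Lecture Notes 182, 1993.
- [Ha] P. Hall, Finiteness conditions for soluble groups, *Proc. London Math. Soc.* 4 (1954).
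- [Hi] G. Higman, Subgroups of finitely presented groups, *Proc. Roy. Soc. A* 262 (1961).
- [LP] H. Lewis, C. Papadimitriou, Symmetric space-bounded computation, *Theoret. Comput. Sci.* 19 (1982).
- [LS] R. Lyndon, P. Schupp, *Combinatorial Group Theory*, Springer, 1977.
- [Ol] A. Yu. Olshanskii, Space functions of groups, *Trans. Amer. Math. Soc.* 364 (2012); arXiv:1011.0118.
- [Re] O. Reingold, Undirected connectivity in log-space, *J. ACM* 55 (2008).
- [Ri] T. R. Riley, Filling functions, arXiv:math/0603059.
- [St] J. Stallings, Topology of finite graphs, *Invent. Math.* 71 (1983).
- [Tr] H. C. Tran, Geometric embedding properties of Bestvina–Brady subgroups, arXiv:1606.00539.
- [Wa] F. Wagner, Quasi-isometric Higman embeddings and the Dehn function, arXiv:2509.17841.
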